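\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\cP{\mathcal{P}}
\def\cN{\mathcal{N}}
\def\cG{\mathcal{G}}
\def\wt{\widetilde}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Iterated Integrals and a Polynomial Gap for Syllable Length\\
in the Lower Central Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the least number of syllables in a nontrivial word
$a^{\alpha_1}b^{\beta_1}a^{\alpha_2}b^{\beta_2}\cdots$, with exponents in a
field $K$ of characteristic zero, whose iterated integrals of length less
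than $k$ all vanish. For every $K$ this number is either equal to $2k$ for
infinitely many $k$, or at least $k^{1+\varepsilon}$ for all $k$, with
$\varepsilon>0$. The first case occurs exactly when $K$ contains infinitely
many of the numbers $2\cos(2\pi/n)$. In particular, a nontrivial element of
the $k$th term of the lower central series of a free group of rank two has
at least $k^{1+\varepsilon}$ syllables, however large its exponents are.
\end{abstract}

\section{Introduction}

Our subject is the size of the words that lie deep in the lower central
series $F=\gamma_1(F)\supset\gamma_2(F)\supset\cdots$ of the free group $F$
on $a$ and $b$. A reduced word $w$ is an alternating product of {\it
syllables} $a^\alpha$ and $b^\beta$. It traces out a path in the plane, with
one horizontal or vertical side for each syllable. The integrals of $dx$ and
$dy$ along this path vanish precisely when $w\in\gamma_2(F)$.

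Chen's iterated integrals \cite{chen} of $dx$ and $dy$ see the rest of the
series. They are the coefficients of the power series $E(w)$ in noncommuting
variables $X,Y$ obtained from the substitution
\[
a^\alpha\mapsto e^{\alpha X},\qquad b^\beta\mapsto e^{\beta Y}.
\]
The {\it depth} of $w$ is the lowest degree of a nonzero term of $E(w)-1$.
By a theorem of Magnus \cite{magnus}, $w\in\gamma_k(F)$ if and only if $w$
has depth at least $k$.

Fox \cite{fox} showed that a nontrivial element of $\gamma_k(F)$ has length
at least $k/2$, and Malestein and Putman \cite{mp} showed that it has at
least $k$ syllables. In the other direction, Elkasapy and Thom \cite{et} and
then Elkasapy \cite{elkasapy} constructed such elements of length
$O(k^{1.45})$. Recently Keren \cite{keren} raised the lower bound to $2k$
syllables. He found that this is attained for $k=2,3,4$, and left open
whether the constant $2$ can be improved for large $k$. We improve the
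exponent.

\begin{theorem}\label{prelim}
There is an absolute constant $\varepsilon>0$ such that every nontrivial
element of $\gamma_k(F)$ has at least $k^{1+\varepsilon}$ syllables. In a
free group of any rank, every nontrivial element of $\gamma_k$ has at least
$\frac12k^{1+\varepsilon}$ syllables.
\end{theorem}

There is a reason why the arguments of \cite{mp} and \cite{keren} stop at a
linear bound. They apply equally well to words with real exponents, and for
such words $2k$ is the truth. A proof of Theorem~\ref{prelim} therefore has
to use the arithmetic of the exponents, and it has to do so without any
control on their size.

We determine exactly which arithmetic property matters. For a field $K$ of
characteristic zero, let $\sigma_K(k)$ be the least number of syllables in a
nontrivial word with exponents in $K$ and depth at least $k$.

\begin{theorem}[The gap theorem]\label{gap}
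Let $K$ be a field of characteristic zero.
\begin{enumerate}
\item If $k\geq2$ and $K$ contains $2\cos(2\pi/k)$, then $\sigma_K(k)=2k$.
\item If $K$ contains $2\cos(2\pi/n)$ for only finitely many $n$, then there
is an $\varepsilon>0$, depending only on the largest such $n$, with
$\sigma_K(k)\geq k^{1+\varepsilon}$ for all $k$.
\end{enumerate}
\end{theorem}

The second case includes all finitely generated fields and all $p$-adic
fields. Our $\varepsilon$ is effective but very small, and we do not
determine the true exponent of $\sigma_\QQ$. The words in the first case
come from Uhrig's decoupling sequences \cite{uhrig}, whose order of
vanishing was established by Yang and Liu \cite{yl}; the new part of the
theorem is the second case.

Lyons and Xu \cite{lx} recover an axis path from its iterated integrals of
length up to about its number of sides. Applying Theorem~\ref{gap} to one
path followed by the reverse of another gives:

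\begin{corollary}
Two distinct reduced axis paths from the origin of the plane, each having at
most $T$ sides of arbitrary rational lengths, are distinguished by an
iterated integral of length at most $(2T)^{1/(1+\varepsilon)}$. With real
side lengths, length $T$ can be necessary.
\end{corollary}

The proof of Theorem~\ref{gap} rests on the fact, explained in
Section~\ref{corners}, that every iterated integral of length less than $k$
has alternating sum zero over the corners of a word of depth $k$. We try to
split this one relation into a separate relation for each class of corners
that agree up to a given degree. Sections~\ref{isolate} and~\ref{along} show
that, for a short word, the obstruction is a finite orbit of a dynamical
system on an algebraic curve. In the real examples this orbit is a polygon
inscribed in an ellipse. Section~\ref{refine} rules out the obstruction and
carries the splitting up to a degree proportional to $k$. In
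Section~\ref{bigthm} we show that such a splitting costs a constant factor
in the number of syllables, which gives the power of $k$ by induction.
Section~\ref{examples} treats the words with $2k$ syllables.

\section{Notation and Conventions}

A {\it $K$-word} is an element of the free product $K*K$ of two copies of
the additive group, written $a^\alpha$ and $b^\beta$. We write $|w|$ for the
number of syllables in its reduced form. Let $I$ be the ideal of power
series in $X,Y$ without constant term. Depth is unchanged by conjugation,
and by multiplying all exponents of $a$, or of $b$, by a nonzero constant.
If $w\neq1$, then the alternating monomial with one letter for each syllable
has as its coefficient in $E(w)$ the product of the exponents. Hence
\begin{equation}\label{trivial}
\operatorname{depth}(w)\leq|w|.
\end{equation}

To say that $K$ contains $2\cos(2\pi/n)$ means that the minimal polynomial
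of this number has a root in $K$. The exponents of a word generate a
subfield of $K$ that embeds in $\CC$. So in Sections~\ref{corners}
to~\ref{bigthm} we assume that $K$ is a finitely generated subfield of
$\CC$, and that $n_0$ is an integer such that $2\cos(2\pi/n)\notin K$ for
$n>n_0$. We write $\sigma=\sigma_K$.

A {\it curve} is a reduced affine algebraic set of pure dimension one over
$\CC$, possibly empty or reducible. If $W$ is a curve, $\wt W$ is its
normalization and $\overline W\supset\wt W$ is its smooth projective model.
The {\it degree} of a rational function on $W$ is its number of poles on
$\overline W$, with multiplicity. The symbol $\Delta^{O(1)}$ stands for a
quantity bounded by $\Delta^c$ for an absolute constant $c$. Every statement
about $a$, $X$, $x$ has a counterpart for $b$, $Y$, $y$, which we use
without comment.

\section{Iterated Integrals and Corner Sums}\label{corners}

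In this section we regard iterated integrals as functions on a group and
record how their sums over the corners of a deep word behave.

For a monomial $u$ in $X,Y$, let $c_u(g)$ be the coefficient of $u$ in the
series $g$, and put $x=c_X$, $y=c_Y$. Let $G$ be the set of complex series
in $1+I$ that satisfy the shuffle relations: $c_uc_v$ is the sum of $c_{u'}$
over all shuffles $u'$ of $u$ and $v$. It is a group containing every $E(w)$
(see \cite{ree}). Its reduction $G_d$ modulo $I^{d+1}$ is a unipotent
algebraic group, and in particular is torsion-free. It is cut out by
quadratic equations in the affine space with coordinates $c_u$,
$1\leq\deg u\leq d$.

Let $\cP_j$ be the span of the $c_u$ with $\deg u\leq j$, with $\cP_{-1}=0$.
Then $\cP_i\cP_j\subseteq\cP_{i+j}$ on $G$. Thus $\cP_d$ is the space of
affine-linear functions on $G_d$, and a polynomial of degree $m$ on $G_d$
belongs to $\cP_{md}$. Let $\cP_j^a\subseteq\cP_j$ be the span of $1$ and of
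the $c_u$ with $u$ ending in $Y$. These functions are invariant under right
multiplication by $e^{\alpha X}$.

\begin{lemma}\label{decomp}
On $G$ we have $\cP_j=\cP_j^a+\cP_j^b$ and
$\cP_j=\sum_{i=0}^j x^i\,\cP^a_{j-i}$.
\end{lemma}

\begin{proof}
The first equation is clear. If $v$ is empty or ends in $Y$, then
$x\,c_{vX^r}$ equals $(r+1)c_{vX^{r+1}}$ plus coefficients of monomials of
the same degree that end in exactly $r$ letters $X$. The second equation
follows by induction on the number of final letters $X$.
\end{proof}

Let $p_a$ be the linear projection of $G_d$ given by the coordinates in
$\cP_d^a$. For $d\geq1$ the lemma shows that $(p_a,x)$ is a closed
embedding. So the fibers of $p_a$ are the cosets $g\,e^{\CC X}$, which we
call {\it $a$-lines}, and $x$ is a coordinate on each of them. The point
$G_0$ counts as an $a$-line and as a $b$-line.

From now until the end of Section~\ref{bigthm}, $w$ is a nontrivial
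cyclically reduced $K$-word of depth at least $k\geq2$ that begins with a
power of $a$ and ends with a power of $b$. Put $T=|w|$. The {\it corner}
$g_i$ is the image under $E$ of the product of the first $i$ syllables.
Modulo $I^k$ we have $g_T=g_0$, so we take the indices in $\ZZ/T$. The {\it
$d$-class} of a point $g\in G_d$, for $d<k$, is the set of $i$ such that
$g_i$ reduces to $g$.

\begin{definition}
For $B\subseteq\ZZ/T$ and $P\in\cP_{k-1}$, let
\[
\xi_B(P)=\sum_{i\in B}(-1)^iP(g_i).
\]
The {\it order} $\ord B$ is the largest $j\leq k$ such that $\xi_B$ vanishes
on $\cP_{j-1}$. When $B$ is the $d$-class of $g$ we write $\xi_g$ and
$\ord g$.
\end{definition}

\begin{proposition}\label{formal}
\begin{enumerate}
\item The sum of $\xi_g$ over the points $g$ of an $a$-line of $G_d$
vanishes on $\cP^a_{k-1}$. The set $\ZZ/T$ has order $k$.
\item If $B'\subseteq B$ and some $f\in\cP_j$ is $1$ at the corners in $B'$
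and $0$ at the other corners in $B$, then $\ord B'\geq\ord B-j$.
\item If $i\neq j$ and $g_i\equiv g_j\bmod I^d$ with $1\leq d\leq k$, then
both arcs of $\ZZ/T$ between $i$ and $j$ have length at least $\sigma(d)$.
\item For $1\leq d<k$, an $a$-line of $G_d$ carries at most $4T/\sigma(d)$
indices.
\end{enumerate}
\end{proposition}

\begin{proof}
The indices on an $a$-line come in pairs $\{2i,2i+1\}$, and a function in
$\cP^a_{k-1}$ takes the same value on both members of a pair. With
Lemma~\ref{decomp} this gives (1). For (2), note that
$\xi_{B'}(P)=\xi_B(fP)$. In (3), each arc spells a nontrivial reduced word
of depth at least $d$. Finally, if two even indices lie on one $a$-line,
then an arc between them, followed by a suitable power of $a$, is a
nontrivial reduced word of depth greater than $d$. So the arc has length at
least $\max(2,\sigma(d)-1)\geq\sigma(d)/2$, and (4) follows.
\end{proof}

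\section{Points That Cannot Be Isolated}\label{isolate}

Proposition~\ref{formal}(2) splits off the class of any point that can be
separated from the others by a polynomial of low degree. Here we show that
the remaining points lie on a curve of low degree. Statements of this kind
belong to the theory of Cayley--Bacharach sets (see \cite{bgm,egh}); we give
a direct proof of the one we need.

\begin{lemma}\label{greedy}
Suppose $\Xi$ is a finite set, $U$ is a space of functions on $\Xi$ that
contains the constants and separates points, and $r\geq1$. Then there is a
subset $\Xi_0$ with $\dim U|_{\Xi_0}\leq|\Xi|/r$ such that the indicator
function of each point outside $\Xi_0$ is a product of at most $2r+1$
elements of $U$.
\end{lemma}

\begin{proof}
Regard the points as pairwise nonproportional vectors in $U^*$. Remove from
$\Xi$ a maximal independent set $J_1$, then a maximal independent set $J_2$
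of what remains, and so on up to $J_r$. The span $S$ of the remainder has
dimension at most $|J_r|\leq|\Xi|/r$. Let $\Xi_0=\Xi\cap S$.

Let $g\notin\Xi_0$. One element of $U$ vanishes on $S$ and not at $g$. If
$g$ is not in the span of $J_i\smallsetminus\{g\}$, one element vanishes on
this set and not at $g$. Otherwise choose a point $g'$ that occurs in the
expansion of $g$. Then $g$ lies neither in the span of $g'$ nor in that of
$J_i\smallsetminus\{g,g'\}$, so two elements suffice.
\end{proof}

Say that $g\in\Xi\subset G_d$ is {\it $m$-isolated} if some polynomial of
degree at most $m$ vanishes on $\Xi\smallsetminus\{g\}$ and not at $g$. If
$|\Xi|\leq m$, then every point is $m$-isolated.

\begin{proposition}\label{curve}
Suppose $\Xi\subset G_d(K)$ is finite, $9|\Xi|\leq\Delta m$ and
$m\geq10\Delta$. Let $\Sigma$ be a nonempty set of points of $\Xi$ that are
not $m$-isolated. Then $\dim\cP_d|_\Sigma\leq\Delta$, and there is a curve
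$Z\subseteq G_d$ such that
\begin{enumerate}
\item $\deg Z\leq9|\Xi|/m$, and each component of $Z$ is defined over $K$;
\item $|\Sigma\smallsetminus Z|\leq3\Delta^5$;
\item every polynomial of degree at most $\Delta$ that vanishes on $\Sigma$
vanishes on $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $q=|\Xi|/m>1$. For $1\leq i\leq m/10$, apply Lemma~\ref{greedy} to the
polynomials of degree at most $i$, with
$r=\lfloor(m/i-1)/2\rfloor\geq m/4i$. Their restrictions to $\Sigma$ span a
space of dimension at most $4iq$. The case $i=1$ is the first assertion.

Let $s=\sum\lambda_uc_u$ and $t=\sum\lambda'_uc_u$ be linear forms whose
coefficients are algebraically independent over $K$, and take
$i=\lceil8q\rceil$. There are more than $4iq$ monomials of degree at most
$i$ in $s,t$. So there is a nonzero squarefree polynomial $\Phi(s,t)$ over
$K(\lambda,\lambda')$, of degree at most $9q\leq\Delta$, that vanishes on
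$\Sigma$. Since $s$ is injective on $\Sigma$, B\'ezout's theorem shows that
the partial derivative $\Phi_t$ vanishes at no more than $\Delta+\Delta^2$
points of $\Sigma$.

The points of $\Sigma$ are $K$-rational, so we may differentiate the
equation $\Phi(s(g),t(g))=0$ with respect to $\lambda'_u$. This gives
\[
\Phi^{(u)}(s(g),t(g))+c_u(g)\,\Phi_t(s(g),t(g))=0,
\]
where $\Phi^{(u)}$ is obtained by differentiating the coefficients of
$\Phi$. Hence the other points of $\Sigma$ lie in the image of the plane
curve $\Phi=0$ under the rational map $(-\Phi^{(u)}/\Phi_t)_u$. The closure
of this image is a union of at most $\Delta$ points and irreducible curves
of degree at most $\Delta^2$.

Let $Z$ be the union of those of the curves that contain more than
$\Delta^4$ points of $\Sigma$. Then (2) holds. By B\'ezout's theorem (3)
holds, so $Z\subseteq G_d$. For the same reason each component is fixed by
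all automorphisms of $\CC$ over $K$, and is therefore defined over $K$. The
projection $(s,t)$ is generic over $K$, so it preserves the degree of $Z$.
By (3) it maps $Z$ into $\Phi=0$, and this proves (1).
\end{proof}

\section{Corner Sums along a Curve}\label{along}

We now set up one step of the splitting and describe the corner sums of low
order that can survive it. Suppose we are given positive integers $m,\Delta$,
a number $\kappa$, and degrees $0\leq d_0<d_1\leq d<k$ with $d_1$ dividing
$d$, such that:
\begin{itemize}
\item[(H1)] every $d_0$-class has order at least $\kappa$;
\item[(H2)] every $a$-line and $b$-line of $G_{d_0}$ carries at most
$\Delta m/9$ indices, and $m\geq10\Delta$.
\end{itemize}
We may assume that $\kappa$ is an integer. Let
\[
\Sigma=\{g\in G_d\mid\ord g<\kappa-md\}.
\]
For a $d_0$-class $B$, let $\Xi_B\subset G_d$ be the set of reductions of
its corners and put $\Sigma_B=\Sigma\cap\Xi_B$. By
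Proposition~\ref{formal}(2), no point of $\Sigma_B$ is $m$-isolated in
$\Xi_B$. Proposition~\ref{curve} provides a curve $Z_B$, which we take to be
empty if $\Sigma_B$ is. It lies over a single point of $G_{d_0}$.

Let $W_B$ be the union of the components of $Z_B$ on which some function in
$\cP_{d_1}$ is nonconstant, and let $W=\bigcup_BW_B$. Then
\begin{equation}\label{degW}
\deg W\leq9T/m,
\end{equation}
and $\Sigma_B\smallsetminus W$ has $\Delta^{O(1)}$ images in $G_{d_1}$. We
need one more hypothesis:
\begin{itemize}
\item[(H3)] there are $\ell_a\in\cP^a_{d_1}$ and $\ell_b\in\cP^b_{d_1}$ that
are nonconstant on every component of $W$.
\end{itemize}
Under (H3) the closure of $p_a(W)$ is a curve, and $p_a$ lifts to a map
$\wt p_a$ from $\wt W$ to its normalization.

At a general point of $W$, Proposition~\ref{formal}(1) says that a corner
sum of low order must be balanced by another one on the same $a$-line. At a
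singular point several branches of $W$ are mixed together. The next
proposition separates them, by reading off the contribution of each branch
from the sums at the general points.

\begin{proposition}\label{propagate}
Assume (H1)--(H3). There are an integer
$D\geq\kappa-md-d\Delta^{O(1)}$ and a finite set $\cN\subset\wt W$ with the
following properties.
\begin{enumerate}
\item If $z\in\cN$ and $\wt p_a$ is unramified at $z$, then the fiber of
$\wt p_a$ through $z$ contains another point of $\cN$. The same holds for
$\wt p_b$.
\item For each $B$, the points of $\Xi_B$ that have order at most $D$ and
are not images of points of $\cN$ have $\Delta^{O(1)}$ images in $G_{d_1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it Special points.} Choose generic linear forms $s,t$. They map $W_B$
birationally onto a plane curve $\Phi_B(s,t)=0$, where $\Phi_B$ has degree
$\deg W_B\leq\Delta$ and is monic of that degree in $t$. At each point at
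infinity, $s$ has a pole of the largest order possible for a linear form.
The {\it height} of a regular function $\rho$ on $\wt W_B$ is the least
$h\geq0$ such that $\rho/s^h$ is regular at infinity.

Let $Q_B=\prod_v(\ell_a-v)$, where $v$ runs over the values of $\ell_a$ on
$\Sigma_B\smallsetminus W$. There is a positive $M=\Delta^{O(1)}$ such that
$Q_B\,\partial_t\Phi_B$ has at most $M$ zeros on $\overline W_B$, with
multiplicity. We call its zeros on $\wt W_B$ {\it special}. A nonspecial
point is the only point of $\wt W$ over its image in $W$. By the {\it jet}
of a function at a point we mean its class modulo the $M$th power of the
maximal ideal.

Let $L$ be an $a$-line of $G_{d_0}$. By (H2), at most $\Delta$ classes $B$
on $L$ have $\Sigma_B\neq\emptyset$, and the union $W_L$ of their curves has
degree at most $\Delta$. Let $V_L$ be the normalization of the closure of
$p_a(W_L)$. Call a point of $V_L$ {\it bad} if it is the image of a special
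point, or lies over a singular point of that closure, or gives $\ell_a$ a
value that it takes at a point of $\Sigma\smallsetminus W$ over $L$. There
are $\Delta^{O(1)}$ bad points.

All the components in question have genus at most $\Delta^2$. By the
Riemann--Roch theorem there is an $h=\Delta^{O(1)}$ with two properties.
First, arbitrary jets at the special points of $\wt W_B$ are realized by a
function of height at most $h$. Second, arbitrary jets at the bad points and
one further point of $V_L$ are realized by a function whose poles are
bounded by $h$ times those of $\ell_a$. The pullback of such a function to
$\wt W_B$ is regular and has height at most $h$. We choose $h$ to work for
$b$-lines as well.

{\it A vanishing statement.} Suppose $\rho$ has height at most $2h+1$ on
$\wt W_B$ and has zero jet at every special point. Then
$\rho'=\rho/(Q_B\,\partial_t\Phi_B)$ is regular, of height at most $2h+1+M$.
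Consider
\[
\Theta(s_0,t_0)=\sum_{s(z)=s_0}\rho'(z)\,\frac{\Phi_B(s_0,t_0)}{t_0-t(z)}.
\]
Its coefficients as a polynomial in $t_0$ are traces of regular functions,
so $\Theta$ is a polynomial. The growth of these coefficients at infinity
shows that $\deg\Theta\leq2h+1+M+\Delta$. On $\wt W_B$ we have
$\Theta(s,t)=\rho'\,\partial_t\Phi_B$. Thus $\rho$ is the restriction of the
polynomial $Q_B\Theta$, which vanishes on $\Sigma_B\smallsetminus W$ and has
degree at most some $e=\Delta^{O(1)}$.

Put $D=\kappa-md-de-1$. For a nonspecial point $z$ let $\xi_z$ be the corner
sum of its image, restricted to $\cP_D$. It is zero unless the image is in
$\Sigma$. For $P\in\cP_D$ define
\[
\Lambda_B(\rho,P)=\sum_{z\in\wt W_B\ \text{nonspecial}}\rho(z)\,\xi_z(P).
\]
With $\rho$ as above, $Q_B\Theta P\in\cP_{\kappa-md-1}$. So
$\xi_B(Q_B\Theta P)=0$ by (H1), and only the points of $\Sigma_B\cap W$ at
which $\rho\neq0$ contribute to this sum. Therefore
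\begin{equation}\label{vanish}
\Lambda_B(\rho,P)=0\quad\text{if $\rho$ has height $\leq2h+1$ and zero jets
at the special points.}
\end{equation}

{\it Local forms.} We attach to each $z\in\wt W_B$ a bilinear form
$\Lambda_z$ on pairs consisting of a jet at $z$ and an element of $\cP_D$.
If $z$ is nonspecial, put $\Lambda_z(\rho,P)=\rho(z)\xi_z(P)$. If $z$ is
special, choose $\chi_z$ of height at most $h$ with jet $1$ at $z$ and jet
$0$ at the other special points. For $\rho$ of height at most $h+1$ put
\[
\Lambda_z(\rho,P)=-\Lambda_B(\chi_z\rho,P).
\]
By (\ref{vanish}) this depends only on the jet of $\rho$ at $z$. Applying
(\ref{vanish}) to $(1-\sum\chi_z)\rho$ gives
\begin{equation}\label{residue}
\sum_{z\in\wt W_B}\Lambda_z(\rho,P)=0\quad\text{for all $\rho$ of height
$\leq h$.}
\end{equation}

Let $\cN=\{z\mid\Lambda_z\neq0\}$. A point of $\Xi_B$ of order at most $D$
lies in $\Sigma_B\smallsetminus W$, or is the image of a special point, or
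is the image of a point of $\cN$. This proves (2).

Now let $z$ be as in (1), lying over the $a$-line $L$ of $G_{d_0}$, and put
$u=\wt p_a(z)\in V_L$. Since $x$ is constant on each $d$-class, we have
$\Lambda_z(x\rho,P)=\Lambda_z(\rho,xP)$ for $P\in\cP_{D-1}$. By
Lemma~\ref{decomp} there are then a jet $\rho$ and a function $P\in\cP_D^a$
with $\Lambda_z(\rho,P)\neq0$. As $\wt p_a$ is unramified at $z$, we may
take $\rho$ to be the pullback, of height at most $h$, of a function on
$V_L$ that has zero jet at every bad point other than $u$.

Add the equations (\ref{residue}) over the classes $B$ on $L$, and group the
terms by their images $u'\in V_L$. If $u'\neq u$ is bad, each term over $u'$
is zero. If $u'\neq u$ is not bad, the points over it are nonspecial. Their
images are distinct points of one $a$-line of $G_d$, and they include all
points of $\Sigma$ on that line. So their terms add up to zero by
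Proposition~\ref{formal}(1). Hence the terms over $u$ add up to zero, and
the term at $z$ is not the only nonzero one.
\end{proof}

\begin{corollary}\label{split}
Assume (H1)--(H3), and let $d_0<d'\leq d_1$. If $\cN\cap\wt W_B$ has at most
$2\Delta$ images in $G_{d'}$ for each $B$, then every $d'$-class has order
at least $\kappa-md-d\Delta^{A_0}$, where $A_0$ is an absolute constant.
\end{corollary}

\begin{proof}
Let $B'\subseteq B$ be a $d'$-class. The points of $\Xi_B$ of order at most
$D$ have $\Delta^{O(1)}$ images in $G_{d'}$. Choose a polynomial $f$ of
degree $\Delta^{O(1)}$ on $G_{d'}$ that is $1$ at the point of $B'$ and $0$
at the rest of these images. Whenever $fP\in\cP_D$ we have
$\xi_{B'}(P)=\xi_B(fP)=0$.
\end{proof}

\section{Refining the Classes}\label{refine}

We apply Corollary~\ref{split} in two situations. The passage from degree
$0$ to degree $1$ is the only place where the hypothesis on $K$ is used.
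After it the exponents are constant along our curves, and a group-theoretic
argument takes over. Fix
\[
A=31A_0+100,\qquad N_0=\max(n_0,\,10^4,\,4^A).
\]

\begin{proposition}\label{first}
Suppose $N=\lfloor k^{1/A}\rfloor\geq N_0$ and $T\leq Nk$. Then every
$1$-class has order at least $k-2k/N$.
\end{proposition}

\begin{proof}
We use Section~\ref{along} with
\[
d_0=0,\quad d_1=N^{16},\quad d=N^{28},\quad\Delta=N^{31},\quad
m=\lfloor k/Nd\rfloor,\quad\kappa=k.
\]
Then (H1) and (H2) hold, and $md+d\Delta^{A_0}\leq2k/N$. We may assume
$\Sigma\neq\emptyset$. It suffices to verify (H3) and to show that $\cN$ has
at most $2\Delta$ images in $G_1$. Each relation on $\Sigma$ that appears
below has degree at most $\Delta$ in the coordinates of $G_d$. So it also
holds on $W$, by Proposition~\ref{curve}(3).

{\it Step 1: a dimension count.} An $a$-line that meets $\Sigma$ contains at
least two points of $\Sigma$. For if $g$ were the only one, $\xi_g$ would
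vanish on $\cP^a_{k-md-1}$ by Proposition~\ref{formal}(1), and hence on
$\cP_{k-md-1}$ by Lemma~\ref{decomp}.

For $j\leq d$, let $H(j)$, $H_a(j)$, $H_b(j)$ be the dimensions of the
restrictions of $\cP_j$, $\cP_j^a$, $\cP_j^b$ to $\Sigma$. By what we have
just seen, $\cP^a_{j-1}+x\cP^a_{j-1}$ has dimension $2H_a(j-1)$ on $\Sigma$.
Let $\delta_a(j)=H(j)-2H_a(j-1)\geq0$ be its codimension in
$\cP_j|_\Sigma$. Since $H\leq H_a+H_b$, we have
$\delta_a(j)+\delta_b(j)\leq2(H(j)-H(j-1))$, and so
\begin{equation}\label{defect}
\sum_{j=1}^d\big(\delta_a(j)+\delta_b(j)\big)\leq2H(d)\leq2\Delta.
\end{equation}
Call $j$ {\it good} if $\delta_a(j)+\delta_b(j)\leq N^4$. All but at most
$2d/N$ of the values $j\leq d$ are good.

{\it Step 2: two involutions.} Suppose $\cP^a_{d_1}$ were constant on a
component of $W$. Then $x$ would be nonconstant on it, by
Lemma~\ref{decomp}. For $j\leq d_1$ the functions $x^2,\dots,x^j$ would be
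independent modulo $\cP^a_{j-1}+x\cP^a_{j-1}$, so that
$\delta_a(j)\geq j-1$. This contradicts (\ref{defect}), because
$d_1(d_1-1)/2>2\Delta$. Thus (H3) holds for generic $\ell_a$ and $\ell_b$.

Take a good $j\geq d/2$. There is a nonzero polynomial $q$ of degree at most
$N^4$ such that
\[
q(\ell_a)\,x^2=f_0+xf_1,\qquad f_0,f_1\in\cP^a_{j-1}.
\]
On an $a$-line that contains three points of $W$ this forces $q(\ell_a)=0$,
and $q(\ell_a)$ has only finitely many zeros on $W$. So $p_a$ has degree at
most two over each component of $\overline{p_a(W)}$. Let $\tau_a$ be the
automorphism of $\overline W$ that exchanges the two sheets where the degree
is two and is the identity elsewhere. It is defined over $K$ and fixes the
functions in $\cP^a_d$. Let $\Gamma$ be the group generated by $\tau_a$ and
$\tau_b$.

{\it Step 3: poles have small orbits.} For $z\in\overline W$ and $j\leq d$,
let $\nu_j(z)\geq0$ be the largest order of a pole at $z$ of a function in
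$\cP_j$. Then $\sum_z\nu_d(z)=\deg W\leq\Delta$. Hence
\[
\Pi=\{z\mid\nu_d(z)\geq d/4\}
\]
has at most $4N^3$ points. Since $x^d$, $y^d$ and $\ell_a^{d/d_1}$ belong to
$\cP_d$, the functions $x$ and $y$ have degree at most $N^3$, and $\ell_a$
has degree at most $N^{19}$.

Let $j>N^{20}$ be good and let $f\in\cP_{j-N^{20}}$. There is a nonzero
polynomial $q$ of degree at most $N^4$ with $f\,q(\ell_a)=f_0+xf_1$, where
$f_0,f_1\in\cP^a_{j-1}$. The function $q(\ell_a)$ vanishes to order at most
$N^{23}$ at any point, and $f_0,f_1$ are invariant under $\tau_a$. It
follows that
\[
\nu_j(\tau_az)\geq\nu_{j-N^{20}}(z)-2N^{23}.
\]

If $z$ is a pole of $x$ or $y$, then $\nu_{j_0}(z)\geq d/2$ for
$j_0=\lceil d/2\rceil$. We can choose good values $j_1,\dots,j_{N^4}\leq d$
with $j_{i+1}\geq j_i+N^{20}$ for all $i\geq0$. Since $2N^{27}\leq d/4$,
every point reached from $z$ by at most $N^4$ applications of $\tau_a$ and
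$\tau_b$ lies in $\Pi$. As $|\Pi|<N^4$, the whole orbit $\Gamma z$ lies in
$\Pi$.

{\it Step 4: finite orbits.} By Proposition~\ref{propagate}(1), $\cN$ avoids
the components on which $\tau_a$ or $\tau_b$ is the identity, and it is
stable under $\Gamma$. A component on which $x$ and $y$ are constant has one
image in $G_1$. So it is enough to consider a component $C$ of $\overline W$
that meets $\cN$ and contains a pole $z$ of $x$ or $y$, and to show that
$|\cN\cap C|\leq2$. By Step 3, some power $\psi=(\tau_b\tau_a)^r$ with
$1\leq r\leq4N^3$ fixes $z$, and therefore preserves $C$.

We claim that $\psi$ has infinite order on $C$. Suppose not. Let $K'$ be the
subfield of $K(C)$ generated over $K$ by the functions $x\circ\omega$ and
$y\circ\omega$, for $\omega\in\Gamma$. By Step 3, a linear combination of
these functions has degree at most $4N^6$. By the primitive element theorem,
two such combinations generate $K'$. Riemann's inequality (see
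\cite{stich}, Section 3.11) says that a function field generated by two
functions of degree at most $e$ has genus at most $(e-1)^2$. So the smooth
projective curve of $K'$ has genus at most $16N^{12}$.

The map $\psi$ induces an automorphism of this curve that is defined over
$K$, has a fixed point, and has finite order $n$. If the genus is at least
two, then $n\leq84\cdot16N^{12}$ by Hurwitz's bound. If the genus is one,
then $n\leq6$. If the genus is zero and $n>1$, the multipliers at the two
fixed points are primitive $n$th roots of unity $\zeta^{\pm1}$. Their sum
lies in $K$, so $n\leq n_0$. In every case $n\leq N^{13}$.

Start at a general point $g$ of $C$ and apply $\tau_a,\tau_b$ alternately.
Each step is right multiplication by some $e^{\alpha X}$ or $e^{\beta Y}$.
The exponent is the increment of $x$ or $y$. It is nonzero, because every
component in the orbit of $C$ meets $\cN$. These increments are functions in
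$K'$, so the sequence of exponents has period $2rn$. Let $v$ be the word
given by one period. As the orbit of $g$ closes up, a power of $E(v)$ is
trivial in $G_d$, and then so is $E(v)$. But $|v|=2rn\leq8N^{16}<d$, which
contradicts (\ref{trivial}). This proves the claim.

An automorphism of infinite order with a fixed point exists only on a curve
of genus zero, and there it has at most two periodic points. The points of
the finite set $\cN\cap C$ are periodic, so the proof is complete.
\end{proof}

\begin{proposition}\label{second}
Let $0<\varepsilon\leq1/2A$. Suppose $\sigma(j)\geq j^{1+\varepsilon}$ for
all $j<k$, and $T\leq k^{1+\varepsilon}$. Let $d_0\geq1$, and suppose
$N=\lfloor(k/d_0)^{1/A}\rfloor\geq N_0$. If every $d_0$-class has order at
least $\kappa$, then every $Nd_0$-class has order at least $\kappa-2k/N$.
\end{proposition}

\begin{proof}
Put $R=k/d_0$, so that $R^\varepsilon\leq N$. We use Section~\ref{along}
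with
\[
d_1=Nd_0,\quad d=N^5d_0,\quad\Delta=N^8,\quad m=\lfloor k/Nd\rfloor.
\]
By Proposition~\ref{formal}(4), a line of $G_{d_0}$ carries at most
$4R^{1+\varepsilon}\leq4RN$ indices, so (H2) holds. Since $d_0\geq1$, the
functions $x$ and $y$ take constant values $x(C)$ and $y(C)$ on each
component $C$ of $W$. Hence (H3) follows from Lemma~\ref{decomp}, and $p_a$
and $p_b$ embed each component. Also $md+d\Delta^{A_0}\leq2k/N$. By
Corollary~\ref{split} it suffices to prove that $\cN$ is empty.

Each component has degree at least $d/d_1=N^4$, because
$\ell_a^{d/d_1}\in\cP_d$. By (\ref{degW}) and the inequality
$T/k\leq k^\varepsilon\leq Nd^\varepsilon$, the number $n$ of components
satisfies
\begin{equation}\label{few}
n\leq\frac{9T}{mN^4}\leq\frac{18\,Td}{kN^3}
\leq\frac{18\,d^{1+\varepsilon}}{N^2}<\frac{\sigma(d)}8.
\end{equation}

Form a bipartite graph $\cG$ with one edge for each component $C$, running
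from a vertex $p_a(C)$ to a vertex $p_b(C)$. Label this edge with the word
$a^{x(C)}b^{-y(C)}$. To its two ends attach the curves $Ce^{-x(C)X}$ and
$Ce^{-y(C)Y}$, which depend only on the vertices. Right multiplication by
the label carries the first curve to the second. Distinct edges at a vertex
$p_a(C)$ have distinct values of $x$. So the label of a cyclically reduced
loop with $r$ edges is conjugate to a nontrivial $K$-word with $r$
syllables. In particular, a nontrivial loop with fewer than $\sigma(d)$
edges has nontrivial label in $G_d$.

The labels of the loops at a vertex stabilize the attached curve. This
stabilizer acts freely on the curve, so it is a unipotent group of dimension
at most one, and is abelian. If a connected component of $\cG$ had two
independent cycles, we could take two free generators of its fundamental
group with at most $2n$ edges each. Their commutator would be a nontrivial
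loop with at most $8n$ edges and trivial label in $G_d$, contrary to
(\ref{few}). So each connected component has at most one cycle, and that
cycle has nontrivial label. As $G_d$ is torsion-free, every nontrivial loop
in $\cG$ has nontrivial label in $G_d$.

Suppose $\cN\neq\emptyset$. The maps $\wt p_a$ and $\wt p_b$ are unramified.
So Proposition~\ref{propagate}(1) gives a sequence $z_0,z_1,\dots$ in $\cN$
in which consecutive terms are distinct and lie alternately in one fiber of
$\wt p_a$ and in one fiber of $\wt p_b$. Consecutive terms lie on distinct
components of $W$. Since $\cN$ is finite, $z_i=z_j$ for some $i<j$ of the
same parity. The components visited in between form a cyclically reduced
loop in $\cG$. Its label fixes a point of $G_d$ under right multiplication,
and is therefore trivial. This is a contradiction.
\end{proof}

\section{The Gap Theorem}\label{bigthm}

Once the classes of some degree have high order, we can go on separating
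their corners by elementary means. Doing so in the obvious way shows that
$w$ is nearly as long, in proportion to its depth, as the shorter words it
contains. The next proposition shows that it is longer by a definite factor.

\begin{proposition}\label{gain}
Suppose $T=\sigma(k)\geq40$ and $1\leq d<k$, and suppose every $d$-class has
order at least $0.99k$. If $c>0$ and $\sigma(j)\geq cj$ for $d<j<k$, then
$T\geq1.01\,ck$.
\end{proposition}

\begin{proof}
For $i\neq j$, let $\delta(i,j)$ be the lowest degree in which $g_i$ and
$g_j$ differ. It is less than $k$, by Proposition~\ref{formal}(3) and the
minimality of $T$. Suppose $B$ is a subset of a $d$-class with $\mu\geq2$
elements, and let $\delta(B)>d$ be the least value of $\delta$ on it. Two
indices of $B$ are at distance at most $T/\mu$, so
\begin{equation}\label{spacing}
c\,\delta(B)\leq T/\mu.
\end{equation}
The terms of degree $\delta(B)$ divide $B$ into $r\geq2$ {\it children}
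$B_1,\dots,B_r$, of sizes $\mu_1,\dots,\mu_r$. Some
$f_B\in\cP_{\delta(B)}$ is constant on each child and takes distinct values
on them. Proposition~\ref{formal}(2), applied to a polynomial in $f_B$,
gives $\ord B_i\geq\ord B-(r-1)\delta(B)$.

Define the {\it slack} of $B$ by
\[
s(B)=1-\frac1\mu-\frac cT\ord B.
\]
The same formula gives slack $0$ for a single index. By (\ref{spacing}),
\[
s(B_i)\leq s(B)+\frac r\mu-\frac1{\mu_i}.
\]
Taking the smallest child, we find by induction that slacks are nonnegative.
Multiplying by $\mu_i$ and adding, we get $\sum_i\mu_is(B_i)\leq\mu s(B)$.

Suppose $T<1.01\,ck$. Then every nonempty $d$-class has slack less than
$1/40$. Call a set {\it balanced} if it has as many even as odd indices. The
$d$-classes are balanced, since their orders are positive. Starting from
them, keep replacing a set by its children whenever all of these are
balanced. We arrive at a partition of $\ZZ/T$ into balanced sets, each
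having an unbalanced child, with
\[
\sum_B|B|\,s(B)<T/40.
\]
So more than half of all indices belong to parts of slack less than $1/20$.

Let $B$ be such a part, of size $\mu$. The values of $f_B$ at its even
indices and at its odd indices form two different multisets of size $\mu/2$.
By Newton's identities one of their first $\mu/2$ power sums differs, so
$\ord B\leq\mu\,\delta(B)/2$. Hence
\[
\frac1{20}>s(B)\geq1-\frac1\mu-\frac{c\mu\,\delta(B)}{2T}
\geq\frac12-\frac1\mu.
\]
As $\mu$ is even, this forces $\mu=2$ and $c\,\delta(B)>9T/20$. Thus more
than half of the indices $i$ have a {\it partner} $i'$ of the opposite
parity with $c\,\delta(i,i')>9T/20$. By Proposition~\ref{formal}(3), the
difference $i'-i$ is represented by an integer strictly between $9T/20$ and
$11T/20$.

Choose an integer $l$ with $T/10<l\leq T/8$. There is an $i$ such that both
$i$ and $j=i+l$ have partners. Then $j'-i'$ is represented by an integer
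$l'$ with $0<l'<l+T/10$. Let $v$ and $v'$ be the words spelled by the arcs
from $i$ to $j$ and from $i'$ to $j'$. They begin with different letters, so
$v^{-1}v'$ is a nontrivial word with $l+l'<7T/20$ syllables. Its depth is at
least $\min(\delta(i,i'),\delta(j,j'))$, so it has more than $9T/20$
syllables. This is a contradiction.
\end{proof}

To start the induction we use Keren's bound. His proof \cite{keren} works
for any field of exponents, and we recall it.

\begin{proposition}[Keren]\label{keren}
For $k\geq2$ we have $\sigma_K(k)\geq2k$.
\end{proposition}

\begin{proof}
Substitute $tE_{12}$ for $X$ and $tE_{21}$ for $Y$, where $E_{12},E_{21}$
are elementary $2\times2$ matrices. Then $E(w)$ becomes a matrix
$S\in\mathrm{SL}_2(K[t])$ with $S\equiv1\bmod t^k$. The polynomial
$\operatorname{tr}S-2=-\det(S-1)$ is divisible by $t^{2k}$. It has degree
$T$, its leading coefficient being the product of the exponents.
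\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}(2)]
Let $R_0=N_0^A$, and define $\varepsilon$ by $R_0^\varepsilon=1.01$. Then
$\varepsilon\leq1/2A$, and $\varepsilon$ depends only on $n_0$. We prove
$\sigma(k)\geq k^{1+\varepsilon}$ by induction on $k$. For $k\leq R_0$ this
follows from $\sigma(1)=1$ and Proposition~\ref{keren}.

Let $k>R_0$, and suppose $T=\sigma(k)<k^{1+\varepsilon}$. By
Proposition~\ref{first}, the $1$-classes have order at least $k-2k/N_1$,
where $N_1=\lfloor k^{1/A}\rfloor$. Define
\[
e_1=1,\qquad N_i=\lfloor(k/e_i)^{1/A}\rfloor,\qquad e_{i+1}=N_ie_i,
\]
continuing as long as $N_i\geq N_0$. By Proposition~\ref{second}, the
passage from $e_i$-classes to $e_{i+1}$-classes lowers the order by at most
$2k/N_i$. Since $N_i\geq4^A$ at each step taken, we have $N_i\geq2N_{i+1}$.
So the total loss is at most $6k/N_0<k/100$.

The process ends at a degree $d$ with $k/R_0<d<k$, and every $d$-class has
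order at least $0.99k$. Now Proposition~\ref{gain} with $c=d^\varepsilon$
gives
\[
T\geq1.01\,d^\varepsilon k>1.01\,R_0^{-\varepsilon}k^{1+\varepsilon}
=k^{1+\varepsilon},
\]
contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{prelim}]
The field $\QQ$ contains $2\cos(2\pi/n)$ only for $n=1,2,3,4,6$, so the
first assertion follows. The homomorphism $x_i\mapsto b^iab^{-i}$ embeds the
free group on $x_1,x_2,\dots$ in $F$ and maps $\gamma_k$ into $\gamma_k(F)$.
It takes a word with $T$ syllables to a conjugate of a word with at most
$2T$ syllables.
\end{proof}

\section{Words with $2k$ Syllables}\label{examples}

In this section we prove Theorem~\ref{gap}(1), and see what happens when the
finite orbits excluded in Proposition~\ref{first} do exist. For
$\theta=\pi/2k$ the exponents below are, up to sign and scale, the intervals
of Uhrig's pulse sequence \cite{uhrig}, and the next proposition is a form
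of the theorem of Yang and Liu \cite{yl}. Like theirs, our proof uses
trigonometric polynomials.

\begin{proposition}\label{uhrig}
Let $k\geq2$, $h=\pi/k$, and $\theta\in\RR\smallsetminus h\ZZ$. The word
with $2k$ syllables whose successive exponents are $\sin(\theta+ih)$,
$0\leq i<2k$, has depth at least $k$.
\end{proposition}

\begin{proof}
We construct a series $g(\theta)\in1+I$, defined modulo $I^k$, whose
coefficients of degree $j$ are trigonometric polynomials of degree at most
$j$, and which satisfies
\begin{equation}\label{reflect}
g(-\theta)=g(\theta)\,e^{X\sin\theta},\qquad
g(2h-\theta)=g(\theta)\,e^{Y\sin(h-\theta)}.
\end{equation}
Suppose this has been done in degrees below $j<k$, and let $u$ be a monomial
of degree $j$ ending in $X$. The coefficient $f(\theta)$ of $u$ in
$g(\theta)(e^{X\sin\theta}-1)$ is already determined. By (\ref{reflect}) in
lower degrees it is odd, so $f=\sum_{r=1}^jf_r\sin r\theta$. Since
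$\sin rh\neq0$ for $0<r<k$, we may put
\[
c_u(g(\theta))=-\sum_{r=1}^j\frac{f_r}{2\sin rh}\cos r(\theta-h).
\]
This function is invariant under $\theta\mapsto2h-\theta$ and increases by
$f$ under $\theta\mapsto-\theta$, as (\ref{reflect}) requires. Monomials
ending in $Y$ are treated in the same way, with $\theta$ replaced by
$h-\theta$.

Let $v$ be the word in the statement. Using the two equations
(\ref{reflect}) alternately, $k$ times each, we obtain
$g(\theta+2\pi)\equiv g(\theta)E(v)\bmod I^k$. Hence
$E(v)\equiv1\bmod I^k$.
\end{proof}

The corners of this word lie on an ellipse, and the involutions $\tau_a$,
$\tau_b$ of Section~\ref{refine} correspond to the reflections
$\theta\mapsto-\theta$ and $\theta\mapsto2h-\theta$. Their product is a
rotation of order $k$.

\begin{proof}[Proof of Theorem~\ref{gap}(1)]
The lower bound is Proposition~\ref{keren}, and for $k=2$ the commutator
attains it. Let $k\geq3$. The exponents $\alpha_j=\sin(\theta+2jh)$ of $a$
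in Proposition~\ref{uhrig} satisfy
\[
\alpha_{j+1}=2\cos(2\pi/k)\,\alpha_j-\alpha_{j-1},
\]
and the exponents of $b$ are $(\alpha_j+\alpha_{j+1})/2\cos h$. Choose
$\theta\notin h\ZZ$ so that $\alpha_1/\alpha_0$ is rational. After rescaling
$a$ and $b$, all the exponents lie in $\QQ(2\cos(2\pi/k))$, which embeds in
$K$.
\end{proof}

For $k=4$ and $(\alpha_0,\alpha_1)=(3,1)$ we recover, after rescaling,
Keren's word $a^3b^2ab^{-1}a^{-3}b^{-2}a^{-1}b$. For $k=6$ and
$(\alpha_0,\alpha_1)=(1,3)$ we obtain
\[
a\,b^4a^3b^5a^2b\,a^{-1}b^{-4}a^{-3}b^{-5}a^{-2}b^{-1}\in\gamma_6(F),
\]
so the bound $2k$ is attained in $F$ for $k=6$ as well. By
Theorem~\ref{prelim} it is attained for only finitely many $k$.

\end{document}
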